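\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Qb{\overline{\Q}}
\def\A{\mathcal{A}}
\def\M{\mathcal{M}}
\def\G{\mathcal{G}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the connectedness of Hecke orbits in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every principally polarized abelian variety of dimension $g$ over $\Qb$, there is a set of primes $p$ of positive density such that any two points of its $p$-power Hecke orbit are joined by at most $4g(4g+9)$ congruences modulo places above $p$. No ordinary reduction is assumed. The proof compares the Hodge-Newton filtrations at the various places above $p$. For abelian varieties with trivial endomorphism ring or with complex multiplication, we also prove an arithmetic Lefschetz theorem: away from finitely many primes, the Hecke orbit stays connected in every congruence cover of the moduli scheme.
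\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This article is about the way an isogeny class of abelian varieties over $\Qb$ lies in the moduli scheme $\A$ of principally polarized abelian varieties over $\Z$. Each member of the class spreads out to an arithmetic curve in $\A$, and we ask whether these curves form a connected configuration. For elliptic curves, Kronecker's congruence shows that the curves attached to two $p$-isogenous elliptic curves meet at every place of good reduction above $p$. For arithmetic surfaces there are also general connectedness theorems, due to Ihara \cite{Ih} and Bost \cite{Bos}. Bost's arithmetic Lefschetz theorem says that a sufficiently positive horizontal divisor stays connected in every connected finite \'etale cover.

These arguments do not apply in dimension $g\geq2$. The curves then have codimension $g(g+1)/2\geq 3$, so intersection theory does not force them to meet. A $p$-isogeny need not reduce to the Frobenius or to the Verschiebung, and it is not known that an abelian variety has any place of ordinary reduction. The closest results that I know concern the reductions of an isogeny class at one fixed place, namely the density theorem of Chai \cite{Ch} and the finiteness theorems of Kisin, Lam, Shankar and Srinivasan \cite{KLSS}. I know of no earlier formulation or treatment of the connectedness question for $g\geq 2$.

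We fix some notation. Let $A$ be a principally polarized abelian variety of dimension $g\geq1$ over $\Qb$. Let $T=\prod T_\ell\subset V=\prod' V_\ell$ be its adelic Tate modules, with Weil pairing $\psi$, and fix a symplectic basis of $T$. Let $\A_N$ be the coarse moduli scheme over $\Z[1/N]$ with level $N$ structure, so that $\A=\A_1$. For $h\in\Sp(V)$, the lattice $hT$ with its basis defines a principally polarized abelian variety $A_h$ with level structure, hence a point $x_h\in\A_N(\Qb)$. The $x_h$ form the \emph{Hecke orbit}, and those with $h\in\Sp(V_p)$ form the \emph{$p$-Hecke orbit}. Two points are \emph{congruent} modulo a finite place $w\nmid N$ of $\Qb$ if both have good reduction at $w$ and the two reductions are equal. Our first main result is the following.

\begin{theorem}\label{main1}
For every $A$ there is a set $S$ of primes, of positive lower density, with the following property. If $p\in S$ and $p\nmid N$, then any two points of the $p$-Hecke orbit are joined, inside this orbit, by a chain of at most $4g(4g+9)$ congruences modulo places above $p$.

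If $A$ has no simple factor of type IV, one can take for $S$ the set of all $p$ such that $A$ has good reduction of positive $p$-rank at some place above $p$.
\end{theorem}

The bound depends neither on $A$ and $p$, nor on the degree of the isogeny between the two points.

The idea of the proof is as follows. At a place $w$ of positive $p$-rank, the Newton polygon touches the Hodge polygon. Hence the $p$-divisible group has a non trivial filtration which splits on the special fiber. This is the classical case of the Hodge-Newton filtration of Katz \cite{Ka}. The unipotent radical $U_w\subset\Sp(V_p)$ of the filtration therefore does not change reductions modulo $w$. At a single place this mechanism is well known: it underlies the work of Boyer \cite{Boy}, Harris-Taylor \cite{HT} and Mantovan \cite{Ma} on parabolic induction. Here we let $w$ run through the places of $\Qb$ above $p$, and we show that the groups $U_w$ generate $\Sp(V_p)$ in boundedly many steps.

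The second result concerns isogenies and level structures at all primes at once. Let $G_\ell$ be the connected $\ell$-adic algebraic monodromy group of $A$. For a finite set of primes $\Sigma$, let $V^\Sigma$ be the prime-to-$\Sigma$ part of $V$.

\begin{theorem}\label{main2}
Let $\Sigma$ be a finite set of primes. Assume one of the following.
\begin{enumerate}
\item $\End(A)=\Z$, and $\Sigma$ contains the finitely many $\ell$ for which $G_\ell^{\rm der}$ is anisotropic.
\item $A$ has complex multiplication, and $\Sigma=\emptyset$.
\end{enumerate}
Let $N\geq1$ and let $M$ be a positive multiple of $N$. Then any two points of $\{x_h: h\in\Sp(V^\Sigma)\}$ are joined, inside this set, by a chain of congruences modulo places not dividing $M$.
\end{theorem}

In case (1) we can take $\Sigma=\emptyset$ when $G_\ell=\GSp(V_\ell)$ for all $\ell$, for example when $g$ is odd, $2$ or $6$ \cite{Se3}. The Mumford-Tate conjecture is not assumed. In section 7 we pass to isogenies with arbitrary similitude factor, and we deduce a Lefschetz theorem for finite subsets of the orbit.

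These results do not answer the question in full. For a general $A$ we say nothing about the primes outside $S$, and when $\End(A)=\Z$ we say nothing about isogenies at the anisotropic primes.

Section 2 constructs congruences from the Hodge-Newton filtration, and section 3 contains the group theory. In section 4 we verify its hypotheses for abelian varieties. Theorems \ref{main1} and \ref{main2} are proved in sections 5 and 6.

\section{Hodge-Newton filtration and congruences}

Let $L$ be a finite extension of $\Q_p$ and $H$ a $p$-divisible group over $O_L$. It has a functorial filtration by $p$-divisible groups
\[0\subset H^m\subset H^0\subset H,\]
where $H^m$ is multiplicative, $H^0/H^m$ is connected with connected dual, and $H/H^0$ is \'etale. The filtration is compatible with duality. Over the residue field, which is perfect, it splits functorially.

Let $w|p$ be a place of $\Qb$ at which $A$ has good reduction, and apply this to the $p$-divisible group of $A$ at $w$. We put
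\[M_w=V_p(H^m)\subset V_p .\]
This subspace is isotropic, and its dimension is the $p$-rank of the reduction $A_w$. We have $M_w^\perp=V_p(H^0)$. The subspace $M_w$ is stable under $\End(A)$. If $A$ is defined over a number field $K$, with Galois representation $\rho=(\rho_\ell)$, then $\rho_p(\sigma)M_w=M_{\sigma w}$ for $\sigma\in\Gal(\Qb/K)$.

For an isotropic subspace $M$ of a symplectic space $W$, let $U_M\subset\Sp(W)$ be the group of elements which preserve $0\subset M\subset M^\perp\subset W$ and act trivially on the three graded pieces. We write $U_w=U_{M_w}$.

\begin{proposition}\label{HN}
Suppose $p\nmid N$. For all $u\in U_w$ and $h\in\Sp(V)$, the points $x_{uh}$ and $x_h$ are congruent modulo $w$.
\end{proposition}

\begin{proof}
Let $\phi:A_h\to A_{uh}$ be the quasi-isogeny inducing the identity of $V$. It preserves the polarizations, the prime-to-$p$ Tate modules and the level structures. Choose a finite extension $L$ of $\Q_p$, inside the completion of $\Qb$ at $w$, over which everything is defined and has good reduction. Let $H,H'$ be the $p$-divisible groups of $A_h,A_{uh}$ over $O_L$. It suffices to show that $\phi:H\to H'$ is an isomorphism on special fibers.

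The Tate modules of $H$ and $H'$ are $\Lambda=h_pT_p$ and $u\Lambda$. The Tate modules of their graded pieces are the graded pieces of these lattices for the filtration $M_w\subset M_w^\perp\subset V_p$. Since $u$ acts trivially on ${\rm gr}\,V_p$, we have ${\rm gr}\,\Lambda={\rm gr}\,(u\Lambda)$. By Tate's full faithfulness theorem \cite{Ta2}, $\phi$ induces isomorphisms on the three graded pieces over $O_L$. On the special fiber, $\phi$ is the direct sum of its graded pieces. Hence it is an isomorphism there.
\end{proof}

\section{Unipotent radicals in symplectic groups}

In this section $(W,\psi)$ is a symplectic space of dimension $2g$ over a field of characteristic $0$. We write $t_{e,c}(z)=z+c\,\psi(z,e)e$ for the transvections. If $M$ is isotropic and $e\in M$, then $t_{e,c}\in U_M$.

\begin{lemma}\label{orbits}
Let $M\subset W$ be isotropic and $x\in W$. If $x\notin M^\perp$, then $U_Mx=x+M^\perp$. If $x\in M^\perp\setminus M$, then $U_Mx=x+M$.
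\end{lemma}

\begin{proof}
The inclusions $\subset$ hold by definition. For $e\in M$ and $y\in M^\perp$ put
\[n_{e,y}(z)=\psi(z,e)y+\psi(z,y)e .\]
Then $n_{e,y}\in\mathfrak{sp}(W)$ and $n_{e,y}^2=0$, so $1+n_{e,y}$ is symplectic. Moreover $n_{e,y}$ kills $M$, maps $M^\perp$ into $M$, and maps $W$ into $M^\perp$. Thus $1+n_{e,y}\in U_M$.

If $x\notin M^\perp$, choose $e\in M$ with $\psi(x,e)=1$. For any $y\in M^\perp$ we have $(1+n_{e,y})x=x+y+\psi(x,y)e$, and $t_{e,-\psi(x,y)}$ maps this vector to $x+y$.

If $x\in M^\perp\setminus M$, choose $y\in M^\perp$ with $\psi(x,y)=1$. Then $(1+n_{e,y})x=x+e$ for any $e\in M$.
\end{proof}

We call a non empty set $\M$ of isotropic subspaces of $W$ \emph{ample} if
\begin{itemize}
\item[(a)] no member of $\M$ is strictly contained in another one;
\item[(b)] $\bigcap_{M\in\M}M=0$;
\item[(c)] for every $M\in\M$ there is $M'\in\M$ with $\psi(M,M')\neq0$.
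\end{itemize}

\begin{proposition}\label{gen}
If $\M$ is ample, then every element of $\Sp(W)$ is a product of at most $4g(4g+9)$ elements of $\bigcup_{M\in\M}U_M$.
\end{proposition}

\begin{proof}
Call an element of this union a \emph{move}. We first show that from any $x\neq0$ one can reach, in at most $g+2$ moves, all points of a non empty Zariski open subset of $W$.

By (b) there is $M\in\M$ with $x\notin M$. Suppose that $x\in M^\perp$, and take $M'$ as in (c). Then $x+M$ is not contained in $M'^\perp$, so by lemma \ref{orbits} one move takes $x$ out of $M'^\perp$. Thus, after at most one move, we may assume that $x\notin M_1^\perp$ for some $M_1\in\M$.

By (b) again, we can choose $M_2,\dots,M_r\in\M$ such that the spaces $N_i=M_1\cap\dots\cap M_i$ decrease strictly to $N_r=0$. Then $r\leq g+1$. Put $L_i=x+N_i^\perp$. We claim that $U_{M_i}\cdots U_{M_1}x$ contains a non empty Zariski open subset $O_i$ of $L_i$. For $i=1$ this is lemma \ref{orbits}.

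Suppose $O_i$ is given and $i<r$. The affine space $L_i$ is not contained in $M_{i+1}^\perp$. Otherwise $M_{i+1}\subset N_i\subset M_1$, so $M_{i+1}=M_1$ by (a), and then $N_{i+1}=N_i$. We may therefore shrink $O_i$ so that it misses $M_{i+1}^\perp$. By lemma \ref{orbits},
\[U_{M_{i+1}}O_i=O_i+M_{i+1}^\perp .\]
Since $N_{i+1}^\perp=N_i^\perp+M_{i+1}^\perp$, the affine map $L_i\to L_{i+1}/M_{i+1}^\perp$ is surjective, and so it takes $O_i$ to a Zariski open set. Hence $O_i+M_{i+1}^\perp$ is open in $L_{i+1}$. This proves the claim, and $L_r=W$.

Two non empty Zariski open subsets of $W$ meet. Therefore any non zero vector can be taken to any other one in at most $2g+4$ moves. Fix $0\neq e\in M_1$. Every non trivial transvection has the form $t_{ne,c}=n\,t_{e,c}\,n^{-1}$, with $n$ a product of at most $2g+4$ moves. So it is a product of at most $4g+9$ moves.

Finally, every element of $\Sp(W)$ is a product of at most $4g$ transvections. This is classical: four transvections suffice to take a hyperbolic pair to any other one, and one continues in the orthogonal complement.
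\end{proof}

\section{Multiplicative subspaces at varying places}

From now on $K$ is a number field, Galois over $\Q$, such that:
\begin{itemize}
\item $A$, its polarization and all its endomorphisms are defined over $K$;
\item $K$ splits the center of $\End^0(A)=\End(A)\otimes\Q$;
\item for some prime $\ell_0$, the Zariski closure of the image of $\rho_{\ell_0}$ is connected.
\end{itemize}
Any larger Galois field has the same properties.

We use the theorem of Faltings \cite{Fa}: $V_p$ is a semisimple $\Gal(\Qb/K)$-module with commutant $\End(A)\otimes\Q_p$. Thus a subspace stable under both $\Gal(\Qb/K)$ and $\End(A)$ has the form $eV_p$, with $e$ a central idempotent of $\End(A)\otimes\Q_p$. Its orthogonal is $(1-e^\dagger)V_p$, where $\dagger$ is the Rosati involution.

\begin{proposition}\label{noIV}
Suppose that $A$ has no simple factor of type IV, and has good reduction of positive $p$-rank at $w|p$. Then $\{M_{\sigma w}:\sigma\in\Gal(\Qb/K)\}$ is ample.
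\end{proposition}

\begin{proof}
All the $M_{\sigma w}$ have the same dimension, whence (a). The involution $\dagger$ is trivial on the center, so every subspace $eV_p$ as above is non degenerate. The intersection of the $M_{\sigma w}$ is such a subspace and is isotropic, so it is zero. Their sum is such a subspace and is not zero, so it is not isotropic. Thus two of the $M_{\sigma w}$ are not orthogonal. Since the Galois group permutes them transitively, (c) follows.
\end{proof}

For factors of type IV these two subspaces may be isotropic and non zero. We then have to use all the places above $p$.

\begin{lemma}\label{inter}
If $A/K$ has good reduction at all places above $p$, then $\bigcap_{w|p}M_w=0$.
\end{lemma}

\begin{proof}
The intersection $P$ is stable under $\Gal(\Qb/K)$. Let $r=\dim P$ and let $\chi$ be the $p$-adic cyclotomic character. The inertia group at $w$ acts on $M_w$ through $\chi$. Hence the character $\chi^{-r}\det P$ is unramified above $p$. It is ramified at only finitely many other places, and there inertia has finite image. By class field theory it has finite order. On the other hand, by Weil's theorem, its value on the Frobenius at a good place $v\nmid p$ is an algebraic number of absolute value $(Nv)^{-r/2}$. So $r=0$.
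\end{proof}

The next proof is a variant of the trace argument used by Serre, Katz and Ogus to find ordinary primes in low dimension, see \cite{Og}.

\begin{lemma}\label{trace}
Suppose that $A$ does not have complex multiplication. For all places $v$ of $K$ in a set of density one, and all $w|v$, there is $\sigma\in\Gal(\Qb/K)$ with $\psi(M_w,M_{\sigma w})\neq0$.
\end{lemma}

\begin{proof}
Let $B\subset A$ be an isotypic component without complex multiplication, and let $E$ be the center of $\End^0(B)$. It is a totally real or CM field, on which $\dagger$ is the complex conjugation. The module $V_\ell(B)$ is free over $E\otimes\Q_\ell$, of some rank $n$.

We only consider places $v$ of good reduction whose residue characteristic $p\neq\ell_0$ splits completely in $K$. They have density one. Let $\pi_v$ be the Frobenius endomorphism of the reduction of $B$, and let $a_v$ be its trace over $E\otimes\Q_{\ell_0}$. Then $a_v\in O_E$ (\cite{Ri}, chapter II), and $a_v$ is a sum of $n$ images of $\pi_v$ under $E$-algebra maps $E[\pi_v]\to\Qb$. These are Weil $p$-numbers. Hence
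\[b_v:=a_v\bar a_v/p=\tr(\pi_v)\tr(\pi_v^{-1}),\]
and all conjugates of $b_v$ have absolute value at most $n^2$.

We claim that $b_v\notin O_E$ outside a set of density zero. If $b_v\in O_E$, then $b_v$ lies in a finite set independent of $v$. Since $B$ does not have complex multiplication, Faltings' theorem gives an embedding $\tau:E\to\Qb_{\ell_0}$ such that $G_{\ell_0}$ does not act by scalars on the $\tau$-eigenspace $V_\tau$ of $V_{\ell_0}(B)\otimes\Qb_{\ell_0}$. The semisimple representation $\End(V_\tau)$ is then non trivial. So its character $\gamma\mapsto\tr(\gamma|V_\tau)\tr(\gamma^{-1}|V_\tau)$ is a non constant function on the connected group $G_{\ell_0}$. Each of its fibers meets the Galois image in a closed set of measure zero. The claim now follows from the Chebotarev theorem, see \cite{Se1}.

Suppose $b_v\notin O_E$. As $p$ is unramified in $E$, there is a prime $\lambda|p$ of $E$ such that neither $\lambda$ nor $\bar\lambda$ divides $a_v$. Let $e_\lambda$ be the corresponding primitive central idempotent of $\End(A)\otimes\Q_p$, so that $e_\lambda^\dagger=e_{\bar\lambda}$.

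The isogeny factor of $A_w[p^\infty]$ cut out by $e_\lambda$ has a non zero \'etale part. Otherwise $\pi_v$ would be topologically nilpotent on it. Since $E[\pi_v]\otimes_EE_\lambda$ acts faithfully on this factor, all the Weil numbers above would have positive valuation over $\lambda$, and $\lambda$ would divide $a_v$. Thus $e_\lambda V_p\not\subset M_w^\perp$.

In the same way $e_{\bar\lambda}V_p\not\subset M_w^\perp$, which means that $e_\lambda M_w\neq0$. The sum of the $M_{\sigma w}$ has the form $eV_p$ with $e$ central, so it contains $e_\lambda V_p$. Therefore it is not orthogonal to $M_w$.
\end{proof}

\begin{proposition}\label{dens}
For all primes $p$ which split completely in $K$, outside a set of density zero, $A$ has good reduction at all places above $p$ and the minimal elements of $\{M_w:w|p\}$ form an ample set.
\end{proposition}

\begin{proof}
Discard the finitely many $p$ lying below a place of bad reduction of $A/K$. Condition (a) is clear. Condition (b) is lemma \ref{inter}, since every $M_w$ contains a minimal one.

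If $A$ does not have complex multiplication, discard also the primes below the exceptional places of lemma \ref{trace}. They have density zero. A Galois conjugate of a minimal element is minimal, so (c) holds.

If $A$ has complex multiplication, then $p$ splits completely in all its CM fields, and $A$ is ordinary at all $w|p$ by the Shimura-Taniyama formula. The $M_w$ are then Lagrangian. By (b) they are not all equal, and two distinct Lagrangians are never orthogonal.
\end{proof}

\section{Connectedness modulo $p$}

Let $S$ be the set of primes $p$ such that some set of subspaces $M_w$, with $w|p$ of good reduction, is ample. By proposition \ref{dens}, $S$ has lower density at least $1/[K:\Q]$, and the places of $K$ above $S$ have density one. If $A$ has no simple factor of type IV, then $S$ contains the set described in theorem \ref{main1}, by proposition \ref{noIV}. So theorem \ref{main1} is contained in the following.

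\begin{theorem}\label{local}
Let $p\in S$, $p\nmid N$, $a\in\Sp(V_p)$ and $h\in\Sp(V)$. Then $x_h$ and $x_{ah}$ are joined by a chain of at most $4g(4g+9)$ congruences modulo places above $p$. All terms of the chain have the form $x_{bh}$ with $b\in\Sp(V_p)$.
\end{theorem}

\begin{proof}
By proposition \ref{gen} we can write $a=u_m\cdots u_1$, with $u_i\in U_{w_i}$ and $m\leq4g(4g+9)$. Put $h_0=h$ and $h_i=u_ih_{i-1}$. By proposition \ref{HN}, $x_{h_i}$ is congruent to $x_{h_{i-1}}$ modulo $w_i$.
\end{proof}

\section{Application to adelic Hecke orbits}

We now prove theorem \ref{main2}. Let $\Gamma_\ell$ be the image of $\rho_\ell$. We use the following known results.
\begin{itemize}
\item After enlarging $K$, the image of $\rho$ is $\prod_\ell\Gamma_\ell$ (Serre \cite{Se2}).
\item $\Gamma_\ell$ contains an open subgroup of $G_\ell(\Q_\ell)$ (Bogomolov \cite{Bog}).
\item For large $\ell$, the group $G_\ell$ has a reductive model over $\Z_\ell$ (Wintenberger \cite{Wi}), so it is quasi-split. This gives the finiteness asserted in theorem \ref{main2} (1).
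\item An open non compact subgroup of $\Sp(V_\ell)$ is the whole group (Tits, see \cite{Pr}).
\end{itemize}

Fix $N$, $M$ and a finite set $\Sigma$. Let $K(N)=\prod K(N)_\ell\subset\Sp(T)$ be the principal congruence subgroup. For $h,h'\in\Sp(V^\Sigma)$, write $x_h\sim x_{h'}$ if there is a chain as in theorem \ref{main2}. Put
\[\G=\{a\in\Sp(V^\Sigma): x_{ah}\sim x_h\ \text{for all}\ h\in\Sp(V^\Sigma)\}.\]
This is a subgroup. It is closed, because for each $h$ the condition on $a$ defines a union of cosets of an open subgroup. By theorem \ref{local}, it contains $\Sp(V_q)$ for all $q\in S\setminus\Sigma$ with $q\nmid M$.

The group $\G$ is normalized by the Galois image. Indeed, let $\gamma=\rho(\sigma)$. Applying $\sigma$, and then the automorphism of $\A_N$ given by $\gamma^{-1}$ modulo $N$, takes $x_h$ to $x_{\gamma h\gamma^{-1}}$. Both operations preserve congruences modulo places not dividing $M$.

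For $\ell\notin\Sigma$, let $H_\ell$ be the closure of the projection of $\G$ to $\Sp(V_\ell)$.

\begin{lemma}\label{proj}
If $H_\ell=\Sp(V_\ell)$ for all $\ell\notin\Sigma$, then $\G=\Sp(V^\Sigma)$.
\end{lemma}

\begin{proof}
The closed group $\G_\ell=\G\cap\Sp(V_\ell)$ is normalized by $H_\ell=\Sp(V_\ell)$. By Faltings' theorem there is a non scalar $\gamma\in\Gamma_\ell$. By Serre's theorem, $\gamma$ with trivial components at the other primes lies in the Galois image. So $\gamma a\gamma^{-1}a^{-1}\in\G_\ell$ for all $a\in\G$. By continuity, $\gamma b\gamma^{-1}b^{-1}\in\G_\ell$ for all $b\in\Sp(V_\ell)$. These commutators are not all central. Since $\Sp(V_\ell)$ is perfect and is simple modulo its center, $\G_\ell=\Sp(V_\ell)$. Finally, the groups $\Sp(V_\ell)$ generate a dense subgroup of $\Sp(V^\Sigma)$.
\end{proof}

As in Chai's work \cite{Ch}, endomorphisms of the reductions give further Hecke symmetries. Write $c(\xi)=(1+\xi)(1-\xi)^{-1}$ for the Cayley transform.

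\begin{lemma}\label{cayley}
Let $w$ be a place of good reduction, of residue characteristic $q\nmid M$, with $q\in S\cup\Sigma$. Let $\ell\notin\Sigma\cup\{q\}$. Then $c(\xi)\in H_\ell$ for every $\xi\in\mathfrak{sp}(V_\ell)\cap(\End(A_w)\otimes\Q_\ell)$ such that $1-\xi$ is invertible.
\end{lemma}

\begin{proof}
By weak approximation there is $\eta\in\End^0(A_w)$ with $\eta^\dagger=-\eta$, as close as we like to $\xi$ at $\ell$, and to $0$ at the primes of $\Sigma\cup\{q\}$. Then $\alpha=c(\eta)$ is a quasi-isogeny of $A_w$ which preserves the polarization. It is an automorphism of $A_w[q^\infty]$, and it lies in $K(N)_{\ell'}$ for $\ell'\in\Sigma\setminus\{q\}$. Let $a\in\Sp(V^\Sigma)$ have the components of $\alpha$ outside $\Sigma\cup\{q\}$, and be trivial at $q$. It suffices to show that $a\in\G$.

If $h$ is trivial at $q$, then $\alpha$ induces an isomorphism between the reductions of $x_h$ and $x_{ah}$ at $w$. This finishes the proof if $q\in\Sigma$. Otherwise $\Sp(V_q)\subset\G$. Writing $h=h_qh^q$ with $h_q\in\Sp(V_q)$ and $h^q$ trivial at $q$, we get $x_{ah}\sim x_{ah^q}\sim x_{h^q}\sim x_h$.
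\end{proof}

\begin{proof}[Proof of theorem \ref{main2}]
(1) Fix $\ell\notin\Sigma$. Consider the places $w$ of good reduction of $A/K$ lying above primes $q\in S$ with $q\nmid\ell M$. Their Frobenius elements $\pi_w$ are dense in $\Gamma_\ell$. By Tate's theorem \cite{Ta1}, $\pi_w$ is semisimple and its commutant lies in $\End(A_w)\otimes\Q_\ell$. So lemma \ref{cayley} applies to the centralizer $\mathfrak z_w$ of $\pi_w$ in $\mathfrak{sp}(V_\ell)$.

We first show that $H_\ell$ is open. Let $\mathfrak h$ be its Lie algebra. Differentiating $t\mapsto c(t\xi)$ gives $\mathfrak z_w\subset\mathfrak h$. Hence $\mathfrak h$ contains a Cartan subalgebra of $\mathfrak{sp}(V_\ell)$, and so it is its own normalizer in $\mathfrak{sp}(V_\ell)$. Since $\Gamma_\ell$ normalizes $\mathfrak h$, we get ${\rm Lie}\,\Gamma_\ell\subset\mathfrak h\oplus\Q_\ell$. By Faltings' theorem, $V_\ell$ is an absolutely irreducible $\mathfrak h$-module.

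Over $\Qb_\ell$, the algebra $\mathfrak h$ is the sum of the Cartan subalgebra and of some root spaces. The weights of $V_\ell$ have multiplicity one, and the roots are exactly the differences of two distinct weights. Draw an arrow $\epsilon\to\epsilon'$ if $\epsilon'-\epsilon$ is a root of $\mathfrak h$. By irreducibility, any weight can be reached from any other one along arrows. If $\epsilon\to\epsilon'\to\epsilon''$ and $\epsilon\neq\epsilon''$, then taking a bracket gives $\epsilon\to\epsilon''$. So all roots occur, and $\mathfrak h=\mathfrak{sp}(V_\ell)$.

We next show that $H_\ell$ is not compact. Since $G_\ell^{\rm der}$ is isotropic, some maximal torus of $G_\ell$ contains the image of a non trivial cocharacter of $\Sp(V_\ell)$ defined over $\Q_\ell$. The $G_\ell(\Q_\ell)$-conjugates of the regular elements of this torus form an open set, which meets $\Gamma_\ell$. So some $\pi_w$ commutes with such a cocharacter. Let $\xi$ act by $1$, $0$, $-1$ on its positive, zero and negative weight spaces. Then $\xi\in\mathfrak z_w$, and $c(t\xi)\in H_\ell$ has the eigenvalue $(1+t)/(1-t)$. This is unbounded as $t\to1$.

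Thus $H_\ell=\Sp(V_\ell)$ by the theorem of Tits, and we conclude by lemma \ref{proj}.

(2) Let $h\in\Sp(V)$. By the Shimura-Taniyama formula, $A$ is supersingular above every prime whose Frobenius, in the Galois closure of the compositum of its CM fields, is the complex conjugation. There are infinitely many such primes. Choose one, $q$, with $q\nmid M$ and $h_q\in\Sp(T_q)$. Then we may replace $h_q$ by $1$ without changing $x_h$.

Apply the two lemmas with $\Sigma=\{q\}$ and $w|q$. For $\ell\neq q$ we have $\End(A_w)\otimes\Q_\ell=\End(V_\ell)$, and the Cayley transforms are dense in $\Sp(V_\ell)$. So $H_\ell=\Sp(V_\ell)$ for all $\ell\neq q$, and $x_h\sim x_1$.
\end{proof}

\section{Application to isogeny classes and their monodromy}

We call a subset of $\A(\Qb)$ \emph{arithmetically connected} if any two of its points lie in a finite subset whose Zariski closure in the $\Z$-scheme $\A$ is connected. The closures of two congruent points meet.

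An isogeny of principally polarized abelian varieties is \emph{polarized} if it multiplies the polarization by an integer. The Hecke orbits above account for the polarized isogenies whose multiplier is a square. To reach the others we use canonical subgroups.

\begin{proposition}\label{frob}
Suppose that $A$ has good reduction at a place $w|p$. There are $h\in\Sp(V_p)$ and a Lagrangian subgroup $C\subset A_h[p]$ such that the closures of $A_h$ and $A_h/C$ in $\A$ meet in characteristic $p$.
\end{proposition}

\begin{proof}
We follow Scholze's use of the Hodge-Tate period map \cite{Sc}. Let $F\subset V_p\otimes\C_p$ be the Hodge-Tate filtration at $w$. It is a Lagrangian subspace. Choose a Lagrangian decomposition $V_p=P\oplus P'$ with $F\cap P'_{\C_p}=0$, so that $F$ is the graph of a map $\varphi:P_{\C_p}\to P'_{\C_p}$. Let $h$ act by $p^n$ on $P$ and by $p^{-n}$ on $P'$. The Hodge-Tate period of $A_h$ is $h^{-1}F$, which is the graph of $p^{2n}\varphi$. As $n\to\infty$ it tends to the $\Q_p$-rational point $P$ of the flag variety.

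Fix $0<\epsilon<1/2$. By \cite{Sc}, lemma 3.3.8, the Hasse invariant has valuation at most $\epsilon$ as soon as the period lies in a suitable neighbourhood of the rational points. So for large $n$, by \cite{Sc}, section 3.2, there is a unique finite flat subgroup $C\subset A_h[p]$ which reduces to the kernel of Frobenius modulo $p^{1-\epsilon}$. By uniqueness $C=C^\perp$. The reduction of $A_h/C$ is the Frobenius twist of that of $A_h$, with its polarization. These two geometric points have the same image in the scheme $\A$.
\end{proof}

\begin{corollary}
The following sets are arithmetically connected.
\begin{enumerate}
\item For any $A$ and any $p\in S$, the class of $A$ under polarized isogenies of $p$-power degree.
\item For $A$ with complex multiplication, its whole polarized isogeny class.
\item For $\End(A)=\Z$, its class under polarized isogenies of degree prime to $\Sigma$. Here $\Sigma$ consists of the primes $\ell$ such that $G_\ell^{\rm der}$ is anisotropic, or such that $A$ has no place of good reduction above $\ell$.
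\end{enumerate}
\end{corollary}

\begin{proof}
The members of the class come from lattices in $V$ which are self-dual for $c\psi$, where $c$ is a positive rational number involving only the allowed primes. For fixed $c$ these lattices form one orbit under the symplectic group at the allowed primes. The hypotheses of theorems \ref{local} and \ref{main2} are invariant under polarized isogenies. So each of these orbits is arithmetically connected. For each allowed prime $p$, proposition \ref{frob} applied to a member of the orbit of $c$ links it to the orbit of $pc$.
\end{proof}

Finally we state the Lefschetz theorem. Let $\overline{\Z}$ be the ring of all algebraic integers.

\begin{corollary}
Let $A$ and $\Sigma$ be as in theorem \ref{main2}. Let $N$ be prime to $\Sigma$, and let $M$ be a positive multiple of $N$. There is a non empty finite subset $Y\subset\A(\Qb)$ of the Hecke orbit of $A$ such that, in each connected component of $\A_N\otimes\overline{\Z}[1/M]$, the set of points above $Y$ has connected Zariski closure.
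\end{corollary}

\begin{proof}
The components are permuted transitively by $\GSp_{2g}(\Z/N)$, so it suffices to treat the component of $x_1$. In it, the points above $A$ are the finitely many $x_h$ with $h\in\prod_{\ell|N}\Sp(T_\ell)$. Join each of them to $x_1$ by theorem \ref{main2}, and let $Y$ be the image in $\A(\Qb)$ of all the terms of these chains. Every point of the component above $Y$ is the translate of one of these terms by an element of $\Sp_{2g}(\Z/N)$. The translated chain lies above $Y$, and it joins this point to a point above $A$.
\end{proof}

In other words, the finite configuration of arithmetic curves defined by $Y$ has as much monodromy modulo $N$ as the whole moduli space. This applies to Mumford's fourfolds \cite{Mu} defined over $\Qb$. They have $\End(A)=\Z$, although their $\ell$-adic Galois images have dimension only $10$, whereas $\Sp_8$ has dimension $36$.

\end{document}
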